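# Projective domains with cocompact automorphism group: a classification without boundary regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the bounded domains in $\mathbb{CP}^d$, $d\ge2$, on which the projective automorphism group acts cocompactly. No boundary regularity, convexity or discreteness is assumed. These domains form a $(d-1)$-parameter family of homogeneous quadric domains, among which only the ball is divisible. We extend the classification to the flag manifolds of all complex simple groups, other than $\mathbb{CP}^1$, and to convex domains in quaternionic projective space. We also prove a finite-volume rigidity theorem for $\mathbb C$-convex domains.

## 1. Introduction

Let $\mathbb K=\mathbb C$ or $\mathbb H$. For a domain $\Omega\subset\mathbb{KP}^d$, let $\operatorname{Aut}(\Omega)$ be the group of projective transformations preserving it. The domain is:

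- *proper* if it is bounded in some affine chart;
- *quasi-homogeneous* if $\operatorname{Aut}(\Omega)$ acts cocompactly;
- *divisible* if a discrete subgroup of $\operatorname{Aut}(\Omega)$ acts cocompactly.

The same terms apply in a flag manifold $\mathbf G/P$, with $\operatorname{Aut}(\Omega)\subset\mathbf G$. A domain in $\mathbb C^d$ is *$\mathbb C$-convex* if its nonempty intersections with complex lines are connected and simply connected.

### Previous results

Zimmer [Z1] proved that a divisible $\mathbb C$-convex domain with $C^1$ boundary, whose closure contains no projective line, is a projective ball. This has been improved in two directions.

*With boundary regularity.* Zimmer [Z2] showed that a proper quasi-homogeneous domain in $\mathbb{KP}^d$ with $C^1$ boundary is a ball. It even suffices that the limit set spans.

*With a discrete group.* Proper divisible domains in $\mathbb{CP}^2$ are balls by Cano–Seade [CS], and bounded convex divisible domains in $\mathbb C^d$ are biholomorphic to symmetric domains by Frankel [F]. Galiay and Tholozan have announced the divisible case for complex Nagano spaces, which include $\mathbb{CP}^d$ (see [Ga]). The divisible case in complex flag manifolds can also be deduced from the classification of holomorphic geometric structures on compact Kähler–Einstein manifolds, due to Kobayashi–Ochiai, Mok–Yeung, Klingler and McKay [KO, Kl, Mc]. We do not claim that case as new.

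For convex divisible domains in $\mathbb{HP}^d$, van Limbeek and Zimmer [vLZ] observed that $\operatorname{Aut}(\Omega)$ is non-discrete. Homogeneity of these domains is a case of [Z3, Conjecture 2.6].

### New results

We drop regularity and discreteness simultaneously. The ball is then no longer the only answer. For a positive definite **real** quadratic form $q$ on $\mathbb K^{d-1}$, put
$$\Omega_q=\{(t,u)\in\mathbb K\times\mathbb K^{d-1}:\operatorname{Re}t>q(u)\}.$$
This domain is proper, since it lies in a projective ball $\{\operatorname{Re}t>c|u|^2\}$. It is homogeneous under the maps
$$(t,u)\mapsto(\lambda^2t,\lambda u),\qquad (t,u)\mapsto(t+w+\ell_b(u)+q(b),\,u+b).$$
Here $\lambda>0$, $w\in\operatorname{Im}\mathbb K$, and $\ell_b$ is the $\mathbb K$-linear form with real part $2q(b,\cdot)$. The boundaries of these domains are known model hypersurfaces in complex projective geometry; see [BE].

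**Theorem A.** *Let $d\ge2$. Every proper quasi-homogeneous domain in $\mathbb{CP}^d$ is projectively equivalent to exactly one of the domains*
$$\Omega_\beta=\Big\{\operatorname{Re}t>\sum_{j=1}^{d-1}\big(|u_j|^2+\beta_j\operatorname{Re}u_j^2\big)\Big\},\qquad 0\le\beta_1\le\dots\le\beta_{d-1}<1.$$
*In particular it is homogeneous. It is a projective ball if and only if $\beta=0$, if and only if its automorphism group is unimodular.*

**Theorem B.** *Let $d\ge2$. A domain $\Omega\subset\mathbb C^d\subset\mathbb{CP}^d$ is a projective ball in each of the following cases.*

1. *$\Omega$ is biholomorphic to a bounded domain, and a closed unimodular subgroup of $\operatorname{Aut}(\Omega)$ acts cocompactly.*
2. *$\Omega$ is $\mathbb C$-convex and contains no complex affine line, and $\Gamma\backslash\Omega$ has finite Kähler–Einstein volume for some discrete $\Gamma\subset\operatorname{Aut}(\Omega)$.*

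For $d\ge2$, part 2 removes the $C^1$ hypothesis from [Z1] and replaces compactness by finite volume. For bounded convex domains, compare [KLW] together with [Kl].

**Theorem C.** *Let $\mathbf G$ be a connected complex simple group of adjoint type and $P\ne\mathbf G$ a parabolic subgroup. Suppose that $(\mathbf G,\mathbf G/P)$ is not $(\mathrm{PGL}_{d+1}(\mathbb C),\mathbb{CP}^d)$ for any $d$. If $\Omega\subset\mathbf G/P$ is proper and quasi-homogeneous, then $P$ has abelian unipotent radical, and $\Omega$ is a $\mathbf G$-translate of the bounded symmetric domain dual to $\mathbf G/P$.*

**Theorem D.** *Let $d\ge2$. Every proper quasi-homogeneous domain in $\mathbb{HP}^d$ that is convex in some affine chart is projectively equivalent to some $\Omega_q$. If it is divisible, it is a projective ball.*

Theorems A and C cover every flag manifold of a complex simple group except $\mathbb{CP}^1$, where quasi-Fuchsian groups rule out rigidity. Theorem C proves [Ga, Conjecture 1.9] for quasi-homogeneous domains in the spaces it covers. Theorem A shows that this conjecture must be modified for $\mathbb{CP}^d$. Theorem D proves [Z3, Conjecture 2.6] for $\mathbb{HP}^d$. We do not treat non-convex quaternionic domains.

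The main new step concerns non-unimodular groups, for which the integral formulas of Kähler geometry fail. We show that, however rough the boundary is, every nonzero $\operatorname{Aut}(\Omega)$-invariant ideal of the Lie algebra contains a matrix of rank one. This produces a translation symmetry, then convexity, and finally a quadric.

## 2. Preliminaries

### The Kähler–Einstein metric

A bounded pseudoconvex domain in $\mathbb C^d$ has a unique complete Kähler metric $g$ with $\operatorname{Ric}=-(d+1)g$ [CY, MY]. By uniqueness, $g$ is invariant under biholomorphisms. A bounded domain with cocompact automorphism group is Kobayashi complete, hence pseudoconvex, so it carries this metric.

### Linear algebra of proper domains

In the rest of this section, $V=\mathbb K^{d+1}$ is a right vector space, $\Omega\subset\mathbb P(V)$ is proper and quasi-homogeneous, and $G=\operatorname{Aut}(\Omega)$. The group $G$ is closed and acts properly [Z2, §3]. Let $\mathfrak g\subset\mathfrak{sl}(V)$ be its real Lie algebra. Fix a compact set $C\subset\Omega$ with $GC=\Omega$. We use the same letter for an element of $G$ and a matrix representing it.

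Call a linear form *zero-free* if its kernel misses $\Omega$. The zero-free forms, together with $0$, form a closed $G$-invariant set, because $\Omega$ is open. This set has nonempty interior, because $\Omega$ is proper.

The first lemma is standard; compare [Z2].

**Lemma 1.** *For $y\in\partial\Omega$ there are $h_n\in G$ with $h_n/\|h_n\|\to T'$ and $h_n^{-1}/\|h_n^{-1}\|\to T$, such that:*

- *$\mathbb P(\ker T')$ misses $\Omega$, $y\in\mathbb P(\operatorname{im}T')$, and $TT'=0$;*
- *for each zero-free $\xi$, the form $\xi T$ is zero or zero-free.*

*Proof.* Choose $p_n\in C$ and $h_n\in G$ with $h_np_n\to y$. Pass to a subsequence so that $p_n\to p$ and both matrix limits exist. For zero-free $\xi$, each of $\xi T$ and $\xi T'$ is zero or zero-free, by closedness. Some $\xi T'$ is nonzero, so $\mathbb P(\ker T')$ misses $\Omega$, and $T'p=y$. Since $y\notin\Omega$, the $h_n$ leave every compact subset of $G$. Thus $\|h_n\|\|h_n^{-1}\|\to\infty$, which gives $TT'=0$. ∎

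For $x\in V$ and a linear form $\eta$, write $x\eta$ for the map $z\mapsto x\,\eta(z)$. Call $Y=x\eta\ne0$ a *vertex* if $\eta(x)=0$ and $I+xw\eta\in G$ for all $w\in\operatorname{Im}\mathbb K$.

In this case $\eta$ is zero-free. Indeed, take a zero-free $\xi$ with $\xi(x)\neq0$ and let $w\to\infty$ along a ray in $\xi(I+xw\eta)/|w|$. In the chart $\{\eta=1\}$, the domain $\Omega$ is invariant under translation by $x\operatorname{Im}\mathbb K$.

**Lemma 2.** *If $Y=x\eta$ and $Y'=x'\eta'$ are vertices and $\eta(x')=\eta'(x)=0$, then $Y'\in\mathbb RY$.*

*Proof.* For zero-free $\xi$ and $[z]\in\Omega$,
$$\xi(z)+\xi(x)w\eta(z)+\xi(x')w'\eta'(z)\ne0\qquad\text{for all }w,w'\in\operatorname{Im}\mathbb K.$$
So, for an open set of pairs $(\xi,z)$, the real hyperplanes $\xi(x)(\operatorname{Im}\mathbb K)\eta(z)$ and $\xi(x')(\operatorname{Im}\mathbb K)\eta'(z)$ of $\mathbb K$ coincide. Their normal vectors $\xi(Yz)$ and $\xi(Y'z)$ are then $\mathbb R$-dependent.

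This is a polynomial condition, so it holds for all $(\xi,z)$. Varying $\xi$ gives $x'\in x\mathbb K$, so we may take $x'=x$. Varying $z$ then gives $\eta'\in\mathbb R\eta$. ∎

The next lemma is a form of the rescaling method of Benzécri and Frankel. Put $\mathbb K^+=\{\operatorname{Re}\tau>0\}$, and view $\Theta=(\mathbb K^+)^m$ in $\mathbb{KP}^m$ by setting the last homogeneous coordinate equal to $1$.

**Lemma 3.** *Let $A_n:\mathbb K^{m+1}\to V$ and $P_n:V\to\mathbb K^{m+1}$ be linear, with $P_nA_n=I$. Suppose that the coordinates of $P_n$ are zero-free, and that each compact subset of $\Theta$ is mapped into $\Omega$ by $A_n$ for large $n$. Then there are $h_n\in G$ such that, along a subsequence, $h_nA_n\to A$ and $P_nh_n^{-1}\to P$. Moreover $PA=I$, the coordinates of $P$ are zero-free, and $A(\Theta)\subset\overline\Omega$.*

*Proof.* Let $\mathbf 1=(1,\dots,1)$. Choose $h_n$ so that $z_n=h_nA_n\mathbf 1$ is a unit vector lying over $C$. A linear form with no zero within distance $\delta$ of $z$ has norm at most $\delta^{-1}$ times its absolute value at $z$.

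The coordinates of $P_nh_n^{-1}$ are zero-free and equal $1$ at $z_n$, so they are bounded. If $\xi$ is zero-free, then $\xi h_nA_n$ is bounded at $\mathbf 1$ and has no zero in a fixed neighbourhood of $\mathbf 1$, so it is bounded. Zero-free forms span, so $h_nA_n$ is bounded. Now pass to limits. ∎

## 3. Proof of Theorem B

The curvature argument below goes back to Kobayashi–Ochiai [KO]. Its second half corresponds to the Mok–Yeung uniqueness theorem (see [Kl]). We need a version that requires only integration by parts.

Suppose $\Omega$ carries the complete Kähler–Einstein metric $g$. Put $\psi=\frac1{d+1}\log\det(g_{i\bar j})$, so that $g_{i\bar j}=\psi_{i\bar j}$. With $\Gamma^k_{ij}$ the Christoffel symbols, define
$$S^k_{ij}=\Gamma^k_{ij}-\delta^k_i\psi_j-\delta^k_j\psi_i,\qquad Q_{ij}=\psi_{ij}-\psi_i\psi_j .$$

Let $f$ be a projective change of coordinates and $\theta=\frac1{d+1}\log\det f'$. Then $f^a_{ij}=f^a_i\theta_j+f^a_j\theta_i$ and $\theta_{ij}=\theta_i\theta_j$, while $\psi$ changes by $\theta+\bar\theta$. Hence $S$ and $Q$ transform as tensors, and both are $\operatorname{Aut}(\Omega)$-invariant. Since $\Gamma^k_{kj}=(d+1)\psi_j$, we have $S^k_{kj}=0$.

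We first construct a linear functional $\mathcal I$ with two properties, on the invariant functions and vector fields built from $g$, $S$ and its covariant derivatives:

- $\mathcal I(f)>0$ if $f\ge0$ and $f\not\equiv0$;
- $\mathcal I(\operatorname{div}Z)=0$.

**Case 1.** Let $H$ be the unimodular subgroup. It acts properly. Indeed, a sequence in $H$ keeping some point in a compact set subconverges to an isometry of $g$. A limit of the normalized matrices agrees with this isometry off its kernel, so it is invertible.

Choose $\chi\in C_c^\infty(\Omega)$ with $\chi\ge0$ and $\int_H\chi(hz)\,dh=1$ for all $z$. Put $\mathcal I(f)=\int\chi f\,dV$. Positivity is clear. For an invariant field $Z$,
$$-\mathcal I(\operatorname{div}Z)=\int_H\int_\Omega\chi(hz)\,Z\chi(z)\,dV\,dh=\int_\Omega\chi\; Z\Big(\int_H\chi(h^{-1}z)\,dh\Big)dV=0,$$
because the Haar measure of $H$ is invariant under inversion.

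**Case 2.** We use two facts from [APS, §2.3]. Every point outside $\Omega$ lies on a complex hyperplane missing $\Omega$. Also, the image of $\Omega$ under a nonzero linear form is simply connected.

We normalize as in [NPZ]. Place any given point of $\Omega$ at $0$. Inductively, let $a_j$ be a point of $\{a_1,\dots,a_{j-1}\}^\perp\setminus\Omega$ nearest to $0$. Use the $a_j$ as a basis.

If the hyperplane $\{\ell=1\}$ misses $\Omega$, then $|\ell(a_k)|\le1$ for all $k$. Hence $\Omega\supset O=\{\sum|z_k|<1\}$. Choose such a hyperplane $\{\ell_j=1\}$ through $a_j$. By minimality, $\ell_j(a_k)=0$ for $k>j$. So $(\ell_j(a_k))$ is unitriangular with entries of modulus at most $1$.

Each $\ell_j(\Omega)$ is simply connected and omits $1$. In particular $\Omega$ is biholomorphic to a bounded domain. It is pseudoconvex by the first fact, so $g$ exists.

Yau's Schwarz lemma [Y] for the maps $\ell_j$, together with Koebe's theorem, gives $g\ge c\,g_{\rm Eucl}$ on $O$. The Schwarz lemma for volume forms [MY], applied to a Euclidean ball in $O$, bounds $\det g$ above near $0$. The constants depend only on $d$. Interior estimates for $\det(\psi_{i\bar j})=e^{(d+1)\psi}$ now bound all derivatives of $\psi$ at $0$.

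Thus $S$ and its covariant derivatives are bounded on $\Omega$. Put $\mathcal I(f)=\int_{\Gamma\backslash\Omega}f\,dV$. By completeness there are compactly supported cutoffs on the quotient that tend to $1$ with gradients tending uniformly to $0$. Since the volume is finite, $\mathcal I(\operatorname{div}Z)=0$.

**Vanishing of $S$.** We have
$$\nabla_{\bar l}S^k_{ij}=\partial_{\bar l}\Gamma^k_{ij}-\delta^k_ig_{j\bar l}-\delta^k_jg_{i\bar l}.$$
Up to sign, $\partial_{\bar l}\Gamma^k_{ij}$ is the curvature tensor. It is divergence-free by the Bianchi identity and the Einstein condition. So $g^{m\bar l}\nabla_m\nabla_{\bar l}S=0$, and integration by parts gives $\mathcal I(|\bar\partial S|^2)=0$. Therefore $S$ is holomorphic and
$$\partial_{\bar l}\Gamma^k_{ij}=\delta^k_ig_{j\bar l}+\delta^k_jg_{i\bar l}.\tag{1}$$

Now let
$$B_{ij}=\nabla_kS^k_{ij}=\partial_kS^k_{ij}+\Gamma^k_{ka}S^a_{ij}-\Gamma^a_{ki}S^k_{aj}-\Gamma^a_{kj}S^k_{ia}.$$
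By (1) and $S^k_{kj}=0$,
$$\nabla_{\bar l}B_{ij}=(d+1-1-1)\,g_{k\bar l}S^k_{ij}.$$
A second integration by parts gives $\mathcal I(|B|^2)=-(d-1)\,\mathcal I(|S|^2)$. As $d\ge2$, we get $S=0$.

**Conclusion.** Substitute $\Gamma^k_{ij}=\delta^k_i\psi_j+\delta^k_j\psi_i$ into the $(2,0)$-part of the curvature, which vanishes. This gives $\delta^k_iQ_{mj}-\delta^k_mQ_{ij}=0$, so $Q=0$.

Thus the real function $\varphi=e^{-\psi}$ satisfies $\varphi_{ij}=\varphi_{\bar i\bar j}=0$. It is therefore a Hermitian form evaluated at $(1,z)$. Positivity of $g_{i\bar j}=-(\log\varphi)_{i\bar j}$ forces the signature to be $(1,d)$. So $\Omega$ lies in the projective ball defined by this form, and $g$ is the restriction of the metric of that ball. By completeness, $\Omega$ is the whole ball. ∎

## 4. Affine groups with translations

**Proposition 4.** *Let $d\ge2$, and let $\Omega\subset\mathbb K^d=\mathbb K\times\mathbb K^{d-1}$ be proper and quasi-homogeneous in $\mathbb{KP}^d$. Suppose that $G=\operatorname{Aut}(\Omega)$ preserves the chart $\mathbb K^d$ and contains the translations by $\mathcal T=\operatorname{Im}\mathbb K\times\{0\}$. Then $\Omega$ is affinely equivalent to some $\Omega_q$, and $G$ is not unimodular.*

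Steps 3 and 4 below are related to Jo's theorem [J] that strictly convex quasi-homogeneous real affine domains are paraboloids. We do not assume strict convexity.

*Proof.* **Step 1: $\Omega$ is a convex epigraph.** By properness, $t-\ell(u)-c$ has no zero on $\Omega$ for a nonempty open set of pairs $(\ell,c)$, where $\ell$ is a $\mathbb K$-linear form and $c\in\mathbb K$. By $\mathcal T$-invariance and connectedness, for these pairs
$$\operatorname{Re}(t-\ell(u)-c)\ \text{ has constant sign on }\Omega.\tag{2}$$
Hence every real line in the closed convex hull of $\Omega$ has direction in $\mathcal T$. It follows that the linear parts of elements of $G$ preserve $\mathcal T$, and therefore $\mathbb K\times\{0\}$.

Put $E=\mathbb K^d/\mathcal T=\mathbb R\times\mathbb K^{d-1}$, $D=\Omega/\mathcal T$, and $e=(1,0)\in E$. The group $\bar G=G/\mathcal T$ acts on $E$ by real affine maps preserving the direction $\mathbb Re$, which we call vertical. It acts properly and cocompactly on $D$.

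The convex hull of $D$ contains no line, so it has an invariant Hilbert metric. By cocompactness there is $\epsilon>0$ such that $D$ contains the Hilbert $\epsilon$-ball about each of its points. So $D$ is open and closed in its convex hull, and is therefore convex.

If one vertical section of $D$ were bounded, all would be. The distance to the nearer endpoint of the section, divided by its length, would then be a positive continuous invariant function with infimum $0$. This contradicts cocompactness. After replacing $t$ by $-t$ if necessary,
$$D=\{(s,u):u\in U,\ s>F(u)\},$$
with $U$ open and convex and $F:U\to\mathbb R$ convex.

**Step 2: $U=\mathbb K^{d-1}$.** Suppose not. Take a Euclidean ball in $U$ touching $\partial U$. We may assume that the contact point is $0$. Let $v$ be the inner unit normal there. By convexity, $\operatorname{Re}(v^*u)>0$ on $U$. After a shear $t\mapsto t-\ell(u)-c$, we may also assume $F\ge0$.

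For $\sigma$ in a compact subset of $\mathbb K^+$ and $n$ large, $v\sigma/n$ lies in the ball. So, if $M_n\to\infty$ fast enough, the homogenizations of
$$A_n(\tau,\sigma)=(M_n\tau,\ v\sigma/n),\qquad P_n(t,u)=(t/M_n,\ n\,v^*u)$$
satisfy the hypotheses of Lemma 3 with $m=2$.

Since $G$ preserves the hyperplane at infinity, the limit $A$ is an injective affine map $\mathbb K^2\to\mathbb K^d$. Thus $\overline\Omega$ contains $A(\operatorname{Im}\mathbb K\times\operatorname{Im}\mathbb K)$, a real affine space of dimension $2\dim\mathcal T$. This contradicts Step 1.

**Step 3: $\bar G$ is transitive on $\partial D$.** Define $a:\bar G\to\mathbb R_{>0}$ by $h(p+e)=h(p)+a(h)e$, and put $N=\ker a$. The height $r(s,u)=s-F(u)$ satisfies $r\circ h=a(h)\,r$.

The set $\overline D$ has an extreme point $y_0$. Choose $h_np_n\to y_0$ with the $p_n$ in a compact subset of $D$. Each $h_n$ maps a ball of fixed radius about $p_n$ into $D$. Their linear parts are bounded, since $\overline D$ contains no line. They tend to $0$, since $y_0$ is extreme.

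So $\bar G$ contains a contraction $\gamma$. Its fixed point has height $0$, since $a(\gamma)<1$. Take this point as the origin, and let $H$ be its stabilizer in $\bar G$. The open ray $\mathbb R_{>0}e$ lies in $D$.

For $b\in\bar G$,
$$\gamma^jb\gamma^{-j}(e)=\gamma^j(b(0))+a(b)e\longrightarrow a(b)e\in D .$$
By properness, $\gamma^jb\gamma^{-j}$ subconverges to some $h\in\bar G$. We have $h(0)=\lim\gamma^jb(0)=0$ and $a(h)=a(b)$. Hence $\bar G=NH$.

Let $y\in\partial D$. For $\epsilon>0$, write $y+\epsilon e=n_\epsilon h_\epsilon k_\epsilon$ with $n_\epsilon\in N$, $h_\epsilon\in H$, and $k_\epsilon$ in a fixed compact subset of $D$. Then $a(h_\epsilon)=\epsilon/r(k_\epsilon)\to0$ as $\epsilon\to0$.

The set $\{h\in H:a(\gamma)\le a(h)\le1\}$ is compact, by properness. Each $h_\epsilon$ is $\gamma^j$ times an element of this set, with $j\to\infty$. So the linear maps $h_\epsilon$ tend to $0$, and
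$$n_\epsilon^{-1}y=h_\epsilon\big(k_\epsilon-r(k_\epsilon)e\big)\to0,\qquad n_\epsilon^{-1}(y+e)\to e.$$
By properness, $n_\epsilon^{-1}$ subconverges to an element taking $y$ to $0$.

**Step 4: $F$ is quadratic.** By Step 3, the map sending $h\in\bar G$ to the $u$-coordinate of $h(0)$ is a surjective submersion. Its composite with $F$ is the $s$-coordinate of $h(0)$. Hence $F$ is smooth. By transitivity, its Hessian has constant rank.

By (2), $F-\operatorname{Re}\ell$ tends to $+\infty$ at infinity for an open set of forms $\ell$. So the image of $dF$ has interior. By Sard's theorem the Hessian is nondegenerate somewhere, hence positive definite everywhere.

After a shear, $dF(0)=0$. Then $\gamma(s,u)=(a(\gamma)s,Lu)$, where $L^j\to0$ and $F(Lu)=a(\gamma)F(u)$. The quadratic Taylor term $q$ of $F$ at $0$ satisfies the same equation. For $u\ne0$,
$$\frac{F(u)}{q(u)}=\frac{F(L^ju)}{q(L^ju)}\longrightarrow1 .$$
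So $F=q$.

Finally, consider the affine vector fields whose linear part preserves $\mathbb K\times\{0\}$. The dilation $(\lambda^2t,\lambda u)$ acts on them with eigenvalues $1$, $\lambda$ and $\lambda^2$. This space contains $\mathfrak g$, and $\lambda^2$ occurs on $\mathfrak g$. So $G$ is not unimodular. ∎

## 5. Proof of Theorem A

Let $\mathbb K=\mathbb C$, and keep the notation of §2.

**Lemma 5.** *Every nonzero $\operatorname{Ad}(G)$-invariant real subspace $\mathfrak a\subset\mathfrak g$ contains a matrix of rank one.*

*Proof.* Take $0\ne X\in\mathfrak a$, and view it as a holomorphic vector field in a chart where $\Omega$ is bounded. We claim that there are a Euclidean ball $B\subset\Omega$ and a point $y\in\partial B\cap\partial\Omega$ such that $X(y)$ is not in the complex tangent space of $\partial B$ at $y$.

Suppose not. We use Bony's flow-invariance argument [Bo]. Let $z(s)$ be an integral curve of $\lambda X$ in $\Omega$, where $\lambda\in\mathbb C$, and let $\delta(s)=\operatorname{dist}(z(s),\partial\Omega)$. At a point where the Lipschitz function $\delta$ is differentiable, let $y$ be a boundary point nearest to $z=z(s)$. By assumption $\langle X(y),z-y\rangle=0$, so
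$$|\delta'|=\frac{|\operatorname{Re}\langle\lambda X(z)-\lambda X(y),\,z-y\rangle|}{|z-y|}\le \mathrm{const}\cdot\delta .$$
Thus the curve never reaches $\partial\Omega$. Hence $\lambda\mapsto e^{\lambda X}z$ is a bounded entire curve for every $z\in\Omega$. This forces $X=0$, and the claim follows.

Let $\ker\xi_y$ be the complex tangent hyperplane of $B$ at $y$, and let $\hat y\in V$ represent $y$. The claim says that $\xi_y(X\hat y)\ne0$.

Apply Lemma 1 at $y$. Any hyperplane through $y$ that misses $B$ equals $\ker\xi_y$. Since $T\hat y=0$, we get $\xi T\in\mathbb C\xi_y$ for every zero-free $\xi$. These forms span, so $T=x\xi_y$ for some $x\ne0$. Therefore
$$\frac{h_n^{-1}Xh_n}{\|h_n^{-1}\|\,\|h_n\|}\longrightarrow TXT'=x\,(\xi_yXT').$$
The limit lies in $\mathfrak a$. It is nonzero because $\hat y\in\operatorname{im}T'$. ∎

*Proof of Theorem A.* Suppose that $\mathfrak g$ is zero or semisimple. Then $|\det\operatorname{Ad}|=1$ on $G$, because $\operatorname{Ad}(G)$ preserves the Killing form. So $G$ is unimodular, and $\Omega$ is a ball by Theorem B.

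Otherwise, let $\mathfrak a$ be the last nonzero term of the derived series of the radical of $\mathfrak g$. It is abelian and $\operatorname{Ad}(G)$-invariant. By Lemma 5 it contains a rank-one matrix $i\,x\eta$. This matrix has trace zero, so $\eta(x)=0$ and $x\eta$ is a vertex.

Two commuting nilpotent matrices of rank one have product zero. Indeed, a nonzero product would force their images to coincide, and then the product vanishes. By Lemma 2, all rank-one elements of $\mathfrak a$ are therefore real multiples of $i\,x\eta$.

It follows that $G$ preserves $\ker\eta$. Proposition 4 applies in the chart $\{\eta=1\}$. It shows that $\Omega\cong\Omega_q$ and that $G$ is not unimodular.

Write $q$ as a Hermitian form plus the real part of a complex quadratic form. The Hermitian part is positive definite. Takagi's factorization puts $q$ in the form $\sum(|u_j|^2+\beta_j\operatorname{Re}u_j^2)$ with $\beta_j\ge0$, and positivity means $\beta_j<1$.

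It remains to show that $\beta$ is a projective invariant. The map $(t,u)\mapsto(t-\sum\beta_ju_j^2,u)$ takes $\Omega_\beta$ biholomorphically onto $\Omega_0$, with Jacobian $1$. Hence $\psi=-\log\rho+\mathrm{const}$, where $\rho=\operatorname{Re}t-q(u)$, and
$$Q=\rho^{-1}\sum\beta_j\,du_j^2 .$$
At $(1,0)$ the metric is $\frac14|dt|^2+|du|^2$. So the singular values of $Q$ with respect to $g$ are $0,\beta_1,\dots,\beta_{d-1}$. By homogeneity they are the same at every point. Projective equivalences preserve $g$ and $Q$, so they preserve $\beta$. ∎

## 6. Proof of Theorem C

Here the maximum principle replaces integration in the method of [KO], so unimodularity is not needed.

The domain $\Omega$ is bounded in a Bruhat cell $\mathbb C^n$. It therefore has an invariant complete metric $g$ with $\operatorname{Ric}=-(n+1)g$. Let $\tau$ be a $\mathbf G$-invariant holomorphic tensor with $p$ upper and $p'$ lower indices. On $\Omega$, Bochner's formula reads
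$$\Delta|\tau|^2=|\nabla\tau|^2+(n+1)(p-p')|\tau|^2.$$
By cocompactness, $|\tau|^2$ attains its maximum. The maximum principle gives
$$p>p'\ \Rightarrow\ \tau=0,\qquad\qquad p=p'\ \Rightarrow\ \nabla\tau=0.\tag{3}$$

By [Z3, Theorem 1.5], a proper quasi-homogeneous domain can exist only if $P$ is maximal. Let $\bigoplus_{j=-k}^k\mathfrak g_j$ be the associated grading of the Lie algebra of $\mathbf G$.

**The case $k\ge2$.** The space $\mathfrak g_{-1}$ defines an invariant subbundle $\mathcal D$ of the tangent bundle $T$, of rank $r$. Put $m=\sum_{j\ge1} j\dim\mathfrak g_{-j}$, so that $m>n$.

The grading element acts on the fibres of $\det\mathcal D$ and $\det T$ by $-r$ and $-m$ respectively. The character group of $P$ has rank one, so $(\det\mathcal D)^m\otimes(\det T)^{-r}$ is equivariantly trivial. This gives a nonzero invariant tensor with $rm$ upper and $rn$ lower indices, contradicting (3).

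**The case $k=1$.** Now $\mathbf G/P$ is an irreducible Hermitian symmetric space of rank at least $2$. Let $o$ be its base point and $\mathbb D\ni o$ the dual bounded symmetric domain. Let $L\subset\mathrm{GL}(\mathfrak g_{-1})$ be the Levi group. It acts irreducibly and contains the scalars, so its Lie algebra $\mathfrak g_0$ is its own normalizer in $\mathfrak{gl}(\mathfrak g_{-1})$.

We use two classical facts, valid in rank at least $2$ [O, ČS].

- (a) Every symmetric bilinear map $A:\mathfrak g_{-1}\times\mathfrak g_{-1}\to\mathfrak g_{-1}$ with $A(v,\cdot)\in\mathfrak g_0$ for all $v$ has the form $A(v,\cdot)=[v,\zeta]$ for a unique $\zeta\in\mathfrak g_1$.
- (b) Every germ of biholomorphism of $\mathbf G/P$ preserving the $L$-structure is induced by an element of $\mathbf G$.

The projection $\operatorname{End}(\mathfrak g_{-1})\to\mathfrak g_0$ that is orthogonal for the trace form defines an invariant tensor $\Pi$ with $p=p'=2$. By (3), $\Pi$ is parallel.

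Translate $\Omega$ so that it contains $o$. The curvature operators $R(v,\bar w)$ at $o$ normalize $\mathfrak g_0$, so they lie in $\mathfrak g_0$. By the Kähler symmetry and (a),
$$R(v,\bar w)=[v,\zeta_w]\quad\text{for some }\zeta_w\in\mathfrak g_1 .$$

The trace of $[v,\zeta]$ on $\mathfrak g_{-1}$ is a fixed nonzero multiple of the Killing pairing of $v$ and $\zeta$. So a map $A$ as in (a) is determined by the linear form $v\mapsto\operatorname{tr}A(v,\cdot)$. Since $\operatorname{tr}R(v,\bar w)=-(n+1)g(v,\bar w)$, we draw two conclusions.

First, $R$ is determined at each point by $g$ and $\Pi$. It is therefore parallel.

Second, $w\mapsto\zeta_w$ is onto $\mathfrak g_1$, so the curvature operators span $[\mathfrak g_{-1},\mathfrak g_1]=\mathfrak g_0$. Hence the elements of $\mathfrak g_0$ that are skew-Hermitian for $g$ form a compact real form of $\mathfrak g_0$.

After moving $\Omega$ by an element of $L$, this real form is the isotropy algebra of $\mathbb D$ at $o$. By Schur's lemma and a further dilation, the Kähler–Einstein metrics of $\Omega$ and $\mathbb D$ agree at $o$. The argument above also applies to $\mathbb D$, so their curvature tensors agree at $o$.

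Both metrics are complete and locally symmetric, and $\mathbb D$ is simply connected. Cartan's theorem gives a Riemannian covering $\pi:\mathbb D\to\Omega$ with $\pi(o)=o$ and $d\pi_o=I$. It preserves the complex structure and $\Pi$, since both are parallel.

The identity component of the stabilizer of $\Pi$ is $L$, so $\pi$ preserves the $L$-structure near $o$. By (b) and analytic continuation, $\pi$ is the restriction of some $h\in\mathbf G$. Thus $\Omega=h\mathbb D$. ∎

## 7. Proof of Theorem D

Let $\mathbb K=\mathbb H$, and keep the notation of §2.

We first note that convexity passes to limits of charts. Suppose that $\Omega$ is convex in the charts $\{\eta_n=1\}$ and that $\eta_n\to\eta\ne0$. Choose coordinates so that the transition maps $\phi_n$ from the limit chart tend to the identity. For $p,p'\in\Omega$ and large $n$, the convex set $\phi_n(\Omega)$ contains fixed balls about $p$ and $p'$. It therefore contains a fixed neighbourhood of the segment $[p,p']$, and hence contains $\phi_n([p,p'])$. So $[p,p']\subset\Omega$.

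Let $\mathcal V$ be the set of vertices $x\eta$ such that, in the chart $\{\eta=1\}$, the domain $\Omega$ is convex and $\Omega+x\mathbb H^+\subset\Omega$. This set is invariant under conjugation by $G$ and under positive scalars. By the preceding paragraph, and because an open convex set is the interior of its closure, $\mathcal V$ is closed in $\operatorname{End}(V)\setminus\{0\}$.

**Step 1: $\mathcal V$ is nonempty.** In a chart where $\Omega$ is convex, take an inscribed ball touching $\partial\Omega$ at $y$, with inner unit normal $v$. Apply Lemma 3 with $m=1$ to the homogenizations of
$$A_n(\tau)=y+v\tau/n,\qquad P_n(z)=n\,v^*(z-y).$$
Let $\eta$ be the last coordinate of the limit $P$, and let $x=A(1,0)$. Then $\eta(x)=0$, and $\Omega$ is convex in the chart $\{\eta=1\}$. Its closure contains $A(0,1)+x\mathbb H^+$. By convexity, $\Omega+x\tau\subset\Omega$ whenever $\operatorname{Re}\tau\ge0$. So $x\eta\in\mathcal V$.

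Suppose that all elements of $\mathcal V$ are real multiples of one another. Then $G$ preserves $\ker\eta$. By Proposition 4, $\Omega\cong\Omega_q$ and $G$ is not unimodular. In particular $G$ has no cocompact lattice, so $\Omega$ is not divisible.

It remains to show that in the other case $\Omega$ is a ball. The subgroup used in Step 2 also appears in [Z2].

**Step 2: two vertices.** Let $x\eta$ be any element of $\mathcal V$, and let $x'\eta'\in\mathcal V$ not be a real multiple of it. By Lemma 2, $\eta(x')$ and $\eta'(x)$ are not both zero.

Suppose that exactly one vanishes, say $\eta(x')=0$. The commutators
$$[x'w'\eta',\,xw\eta]=x'\big(w'\eta'(x)w\big)\eta,\qquad w,w'\in\operatorname{Im}\mathbb H,$$
span $x'\mathbb H\eta$ over $\mathbb R$. Then $\Omega$ contains an affine quaternionic line, contradicting properness. So neither vanishes.

Normalize so that $\eta(x')=1$, and put $\kappa=\eta'(x)$. Write vectors as $xt+x'\sigma+u$ with $u\in\ker\eta\cap\ker\eta'$. Let $Z\subset\mathbb H\setminus\{0\}$ be the image of $\Omega$ under $t\sigma^{-1}$. For $\operatorname{Re}\tau\ge0$, the two vertices give
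$$Z+\tau\subset Z,\qquad Z^{-1}+\tau\kappa\subset Z^{-1}.$$
The first inclusion gives $Z=\{\operatorname{Re}\zeta>\alpha\}$ with $\alpha\ge0$. The second shows that $Z^{-1}$ is unbounded, so $\alpha=0$. It then shows that $\kappa$ is real and positive.

Thus $G$ contains the matrices $\begin{pmatrix}1&w\\0&1\end{pmatrix}$ and $\begin{pmatrix}1&0\\w&1\end{pmatrix}$ for $w\in\operatorname{Im}\mathbb H$, acting on $(t,\sigma)$ and fixing $u$. It therefore contains
$$J_w=\begin{pmatrix}0&w\\-w^{-1}&0\end{pmatrix}\qquad(0\ne w\in\operatorname{Im}\mathbb H),$$
which exchanges $[x]$ and $[x']$. Every nonzero quaternion is a product of two imaginary ones. So, in the chart $\sigma=1$, the products $J_wJ_{w'}$ give all the maps
$$(t,u)\mapsto(\bar c\,t\,c,\ uc),\qquad c\in\mathbb H\setminus\{0\}.$$

The projection of $\Omega$ to the $u$-space is open, convex and invariant under these maps, so it is the whole space. Hence $\Omega=\{\operatorname{Re}t>F(u)\}$, where $F\ge0$ is finite and convex and $F(uc)=|c|^2F(u)$. Also $F(u)>0$ for $u\ne0$, since $\overline\Omega$ contains no quaternionic line.

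Thus $c_1|u|^2\le F(u)\le c_2|u|^2$ with $c_1>0$. So $\Omega$ lies between two projective balls, both tangent to $\mathbb P(\ker\eta)$ at $[x]$. Consequently:

(∗) *$[x]\in\partial\Omega$, exactly one hyperplane through $[x]$ misses $\Omega$, and this hyperplane meets $\overline\Omega$ only at $[x]$.*

**Step 3: the boundary is one orbit.** The set $\Lambda=\{[x]:x\eta\in\mathcal V\}\subset\partial\Omega$ is compact. By Step 2, it is a single $G$-orbit.

Let $y\in\partial\Omega$, and take $h_n,T,T'$ from Lemma 1. The line through $[x]$ and $[x']$ meets $\Omega$, so it is not contained in $\mathbb P(\ker T')$. Say $T'x\ne0$. Then $[T'x]=\lim h_n[x]\in\Lambda$.

Choose a zero-free $\xi$ with $\xi T\ne0$. The hyperplane $\mathbb P(\ker\xi T)$ misses $\Omega$ and contains both $y$ and $[T'x]$. By (∗), $y=[T'x]$.

So $\partial\Omega=\Lambda$ is a compact orbit of a Lie group, hence a smooth submanifold. Near the origin it is the graph of $F$, and $dF(0)=0$. Therefore $F$ is smooth near $0$. Being homogeneous of degree two, $F$ is a quadratic form. It is invariant under unit quaternions, so it is Hermitian. Hence $\Omega$ is a projective ball. ∎
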